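\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\kk}{\mathsf k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\lp}{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Blow-up for NLS with white noise dispersion]{Small data blow-up for the critical nonlinear Schr\"odinger equation with white noise dispersion}
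\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the one-dimensional Schr\"odinger equation with white noise dispersion, the nonlinearity $|u|^8u$ is mass-critical with respect to the Brownian scaling. We prove that at this power every sufficiently small Gaussian, and every even datum close to it, blows up in $H^1$ in finite time with probability close to one. There is thus no mass threshold, and an arbitrarily weak noise in the dispersion destroys global regularity for the defocusing equation. The solution follows a travelling wave of an averaged equation. The fluctuations of Brownian local time drive the width of this wave to zero faster than radiation can deplete its mass.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the modulated nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu+\tfrac12\partial_x^2u\,\partial_tW\pm|u|^{2p}u=0,\qquad u(0)=u_0,\qquad (t,x)\in[0,\infty)\times\R,
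\end{equation}
understood in the mild sense, where $W$ is a standard real Brownian motion. For $u_0\in H^1$ and every continuous path there is a unique maximal solution $u\in C([0,T^*);H^1)$. If $T^*<\infty$, its $H^1$ norm blows up at $T^*$. The mass is conserved, but the energy is not. The sign plays no role, because it is reversed by $(u,W)\mapsto(\bar u,-W)$.

Equation \eqref{nls} models optical fibers with random dispersion management. It is globally well-posed for $p<2$ \cite{dBD10} and also for $p=2$ \cite{DT}, where the deterministic focusing equation blows up. See \cite{CG,R} for pathwise theories. Since $W$ scales like $t^{1/2}$, the mass-critical power of \eqref{nls} is $p=4$. On the basis of simulations, Belaouar, de Bouard and Debussche \cite{BdBD} conjectured that this power separates global existence from blow-up; see also \cite{CD} and the discussions in \cite{R,St}. The question also matters in numerical analysis. The error bounds of Hofmanov\'a, Kn\"oller and Schratz \cite{HKS} for modulated equations assume a regular solution, and well-posedness for general modulations is named there as an open problem. The virial argument for blow-up depends on the energy and on the sign of the nonlinearity, so it does not apply to \eqref{nls}.

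In this work we prove that blow-up does occur at $p=4$, and that it occurs for arbitrarily small data. Theorem~\ref{main} shows that
\begin{equation}\label{intro}
\PP\big(T^*\le\delta^{-33}\big)\longrightarrow1\quad\text{as }\delta\to0,
\end{equation}
uniformly over even deterministic data with $\|u_0-\delta e^{-x^2/2}\|_{H^1}\le\delta^4$. It also identifies the blow-up profile. By contrast, the deterministic mass-critical equation is globally well-posed for small mass. To our knowledge, this is the first proof of blow-up from smooth data for \eqref{nls}.

\textbf{The approach in a nutshell.} In the twisted variable, \eqref{nls} reads $\partial_tv=iF_{W_t}(v)$ for an explicit family of vector fields $F_a$, $a\in\R$. We view the Brownian path as a random quadrature rule for $\int F_a\,da$. As with the randomized quadrature in \cite{HKS}, the leading error is a martingale. For $p=4$, Gaussians are exact travelling waves of the averaged equation, and the linearization about them is an explicit Jacobi matrix. The quadrature error makes the width of the Gaussian diffuse, and it makes the Gaussian radiate mass. We compute both rates and find that collapse wins. Since the mass of the core decreases, the averaging becomes more and more accurate during the collapse.

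The main difficulty is the radiation. Its mass eventually exceeds that of the core, so it is not small in any conserved norm. We show that it stays small in a Strichartz norm because it is a sum of incoherent contributions. These are transported by a linear flow that depends on the future noise. We remove this dependence by a union bound over a finite net of possible histories of the width.

\textbf{Comparison with previous results.} Robert \cite{R} used local time to transfer the deterministic local theory to \eqref{nls}, which for $p=4$ gives local well-posedness in $H^{1/4}$. Blow-up is known when the noise is a smooth potential and the deterministic equation is focusing and supercritical \cite{dBD05}.

Global existence and decay for small data and $2p+1>7$ is stated in \cite{DGM}. We quote this from the summary in \cite{St} and have not checked its precise hypotheses. Read as an unconditional almost sure statement for all times, it is incompatible with \eqref{intro}. Note that for the linear solution, $\int_0^t\|u\|_\infty^8\,ds$ grows like the Brownian local time. For data of size $\delta$ it reaches order one when $t$ is of order $\delta^{-16}$, long before the time scale in \eqref{intro}.

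Several ingredients have a history. Our averaged equation is of the type introduced in \cite{GT,FGH}. Carneiro \cite{C} proved that Gaussians maximize its Hamiltonian at fixed mass and kinetic energy. A formal reduction of a pulse under random dispersion to an equation for its width appears in \cite{ABP}. For rigorous stochastic modulation of KdV solitons see \cite{WH,HZ}. Our linear theory uses Kato's smoothing and adiabatic methods \cite{K66,K50}; local smoothing was used for one-dimensional solitons in \cite{M}.

\textbf{Organization of the paper.} Section~\ref{sec:der} derives the effective dynamics and computes the two rates. Section~\ref{sec:lin} contains the linear estimates. The main theorem is stated and proved in Section~\ref{sec:blow}.

\textbf{Notation.} From now on $p=4$, and all functions of $x$ are even. We put
\[
A=-\tfrac12\partial_x^2,\qquad S(a)=e^{-iaA},\qquad D_\lambda f=\lambda^{-1/2}f(\cdot/\lambda),\qquad T_{\beta,\lambda}=S(-\beta)D_\lambda .
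\]
Let $X=\dot H^{1/4}\subset L^4$ and $\|f\|_\cS=\|S(a)f\|_{L^8_aL^\infty_x}$. We use the standard estimates
\begin{equation}\label{str}
\|S(a)f\|_{L^4_aL^\infty_x}\lesssim\|f\|_2,\qquad \|f\|_\cS\lesssim\|f\|_X,\qquad \||f|^8f\|_X\lesssim\|f\|_\infty^8\|f\|_X .
\end{equation}
The space $H^{r,s}$ has norm $\|\jb x^sf\|_{H^r}$. We write $a\approx b$ if $a\lesssim b\lesssim a$.

\section{Derivation of the effective dynamics}\label{sec:der}

Let $e_0=\pi^{-1/4}e^{-x^2/2}$. After multiplying $u$ by a constant, we may assume that the nonlinearity is $+\Gamma|u|^8u$ with $\Gamma\int e_0^{10}=5/(2\pi)$. Then $v(t)=S(-W_t)u(t)$ solves
\[
\partial_tv=iF_{W_t}(v),\qquad F_a(f)=\Gamma S(-a)\big(|S(a)f|^8S(a)f\big).
\]
For $c\in\mathbb C\setminus\{0\}$, the rescaled function $f(t)=(cT_{\beta,\lambda})^{-1}v(t_0+\lambda^4t)$ solves
\begin{equation}\label{resc}
\partial_tf=iRF_{\widetilde W_t}(f),\qquad R=|c|^8,\qquad \widetilde W_t=\lambda^{-2}(W_{t_0+\lambda^4t}-\beta).
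\end{equation}
Put $P_a(f)=\frac\Gamma5\|S(a)f\|_{10}^{10}$, so that $dP_a(f)g=2\re\jb{F_a(f),g}$. The averaged vector field and its Hamiltonian are
\[
\bar F=\int_\R F_a\,da,\qquad H=\int_\R P_a\,da .
\]
We have $H(cT_{\beta,\lambda}f)=|c|^{10}\lambda^{-2}H(f)$.

Let $\gamma_n=4^{-n}\binom{2n}n$ and $q_n=\gamma_n^{1/2}(4/5)^n$. The even Hermite functions $e_n$, defined by
\[
\sum_{n\ge0}\gamma_n^{1/2}s^ne_n=(1-s)^{-1/2}e^{-x^2s/(1-s)}e_0,
\]
form an orthonormal basis. In this basis $A$ is tridiagonal, with $A_{nn}=n+\frac14$ and $A_{n,n+1}=\frac12\sqrt{(n+1)(n+1/2)}$. The tangent space at $e_0$ of the manifold of Gaussians $cT_{\beta,\lambda}e_0$ is the complex span of $e_0,e_1$. Let $Q$ be the projection onto its orthogonal complement, and set
\[
V=5\Gamma\int_\R S(-a)|S(a)e_0|^8S(a)\,da,\qquad L=A-V .
\]

\begin{lemma}\label{lem:alg}
With $a=\tan\theta$ we have
\begin{equation}\label{Fa}
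F_a(e_0)=\frac5{2\pi}\cos^4\theta\sum_{n\ge0}q_ne^{2in\theta}e_n,\qquad \bar F(e_0)=(A+1)e_0,\qquad H(e_0)=\frac14 .
\end{equation}
If $\eta=Q\eta$, then $D\bar F(e_0)\eta=V\eta$. The matrix $V$ is tridiagonal, with $V_{nn}=\frac{25}4\mu_n$ and $V_{n,n+1}=\mu_n'A_{n,n+1}$, where
\begin{equation}\label{mu}
\mu_n=25^{-n}\sum_{i=0}^n\binom{2n}{2i}\gamma_i16^i,\qquad \mu_n'=5\cdot25^{-n}\sum_{i=0}^n\binom{2n}{2i}\frac{\gamma_i16^i}{i+1}.
\end{equation}
The operator $L$ commutes with $Q$ and is negative definite on $\ker Q$.
\end{lemma}

\begin{proof}
The lens transform gives $F_a(f)=\Gamma\cos^4\theta\,O_\theta^{-1}(|O_\theta f|^8O_\theta f)$, where $O_\theta e_n=e^{-2in\theta}e_n$. Put $m_{nn'}=\int e_0^8e_ne_{n'}/\int e_0^{10}$. A Gaussian integration shows that
\[
\sum_{n,n'}(\gamma_n\gamma_{n'})^{1/2}m_{nn'}s^nt^{n'}=\Big((1-\tfrac45s)(1-\tfrac45t)-\tfrac1{25}st\Big)^{-1/2}.
\]
Expanding in powers of $st/25$ gives $m_{n0}=q_n$, $m_{nn}=\mu_n$ and $m_{n,n+1}=\frac8{25}\mu_n'A_{n,n+1}$. This proves the formula for $F_a(e_0)$. Likewise,
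\[
\jb{DF_a(e_0)\eta,e_n}=\frac5{2\pi}\cos^4\theta\sum_{n'}m_{nn'}\big(5e^{2i(n-n')\theta}\eta_{n'}+4e^{2i(n+n')\theta}\bar\eta_{n'}\big).
\]
The integral $\int\cos^4\theta\,e^{2ij\theta}da$ equals $\pi/2$ for $j=0$, equals $\pi/4$ for $|j|=1$, and vanishes otherwise. This gives the remaining formulas. Finally, $\mu_1'=1$ gives $L_{12}=0$, and $L_{00}=-6$, $L_{01}=-\sqrt2$, $L_{11}=-1$.
\end{proof}

Thus $G_s=e^{is}S(-s)e_0$ solves the averaged equation $\partial_sG=i\bar F(G)$. We next show that this wave has no internal modes.

\begin{lemma}\label{lem:spec}
If $f=Qf\in H^1$, then $\jb{Lf,f}\approx\|f'\|_2^2$ and $\|L^{1/8}f\|_2\approx\|f\|_X$. The operator $L$ has no positive eigenvalue.
\end{lemma}

\begin{proof}
Write $f=\sum_{n\ge2}(-1)^n\gamma_n^{1/2}\chi_ne_n$. Then
\[
\jb{Lf,f}=\sum_{n\ge2}\big(C_n|\chi_{n+1}-\chi_n|^2+\gamma_nd_n|\chi_n|^2\big),
\]
where
\[
C_n=\tfrac14(1-\mu_n')(2n+1)\gamma_n,\qquad d_n=\tfrac14\big((2n+1)\mu_n'+2n\mu_{n-1}'-25\mu_n\big).
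\]
Let $\theta$ be uniform on $[0,\pi]$ and $z=(1+4\cos\theta)/5$. By \eqref{mu}, $\mu_n=\E z^{2n}$ and $\mu_n'=10\,\E[z^{2n}\sin^2\theta]$. The identity $\E[g'(z)\sin^2\theta]=\frac54\E[g(z)\cos\theta]$ then gives
\[
d_n=\tfrac{25}{32}\,\E\big[z^{2n-2}(1-z^2)(3+z-5z^2)\big]\ge-\tfrac{25}{32}(\mu_{n-1}-\mu_n),
\]
because $3+z-5z^2\ge-1$ on $[-\frac35,1]$. We also see that $\mu_n'$ decreases and that $\mu_n'$ and $d_n$ are $O(n^{-3/2})$. Formula \eqref{mu} gives the exact values
\[
\mu_2'=0.456,\qquad \mu_4=0.1554048,\qquad d_2=0.12,\qquad d_3=0.02976,\qquad d_4=0.0087936 .
\]

Let $\mathcal E=\gamma_2d_2|\chi_2|^2+\sum_{n\ge2}C_n|\chi_{n+1}-\chi_n|^2$. Since $1/C_n=4(\gamma_{n+1}^{-1}-\gamma_n^{-1})/(1-\mu_n')$, Cauchy--Schwarz gives, for $n\ge5$,
\[
\gamma_n|\chi_n|^2\le\gamma_n\Big(\frac1{0.045}+\frac4{0.544}\Big(\frac1{\gamma_n}-\frac83\Big)\Big)\mathcal E\le8\mathcal E .
\]
Here we used $\gamma_n\le63/256$. Hence $\jb{Lf,f}\ge(1-\frac{25}4\mu_4)\mathcal E\ge0.028\,\mathcal E$. Also $\jb{Af,f}=\frac14\sum_{n\ge1}(2n+1)\gamma_n|\chi_{n+1}-\chi_n|^2\lesssim\mathcal E$, with $\chi_1=0$. As $V\ge0$, the first claim follows.

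Interpolation gives $\|f\|_X\lesssim\|L^{1/8}f\|_2$. Conversely, $\|L^{1/2}Qg\|_2\lesssim\|g'\|_2$ when $g(0)=0$, by Hardy's inequality. Interpolating for odd extensions gives $\|L^{1/8}Qg\|_2\lesssim\|g\sgn x\|_{\dot H^{1/4}}$. Multiplication by $\sgn x$ is bounded on $\dot H^{1/4}$, which proves the second claim.

Suppose $Lf=\omega f$ with $\omega>0$ and $f\ne0$ real. Then $f=Qf$, and $j_n=C_n(\chi_{n+1}-\chi_n)$ satisfies
\[
j_n=j_{n-1}-\big(\omega\gamma_n+O(n^{-3/2})\big)\chi_n,\qquad \chi_{n+1}=\chi_n+\big(2\pi\gamma_n+O(n^{-3/2})\big)j_n .
\]
Without the errors, and with $\gamma_n$ constant, this recursion preserves
\[
\omega\chi_n^2+2\pi j_{n-1}^2-2\pi\omega\gamma_n\chi_nj_{n-1}.
\]
For large $n$ this form is positive definite and changes by a factor $1+O(n^{-3/2})$ in each step. So $\chi_n^2+j_{n-1}^2$ is bounded below. This contradicts $\sum\gamma_n(\chi_n^2+j_{n-1}^2)\lesssim\|f\|_{H^1}^2$.
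\end{proof}

We now define the two rates. For a functional $\Phi$ let $\cX_a\Phi(f)=d\Phi(f)[iF_a(f)]$. Put $\kk(a,b)=|a|+|b|-|a-b|$ and $c_*=25/(4\pi)$. With everything evaluated at $e_0$, define
\begin{equation}\label{rates}
\begin{gathered}
c_*\Sigma=2\iint\kk(a,b)\,QF_a\otimes\overline{QF_b}\,da\,db,\qquad \alpha=\tr\Sigma,\\
c_*h=\iint\kk(a,b)\,\cX_b\cX_a\log H\,da\,db+2\int_{-\infty}^0\cX_a\log H\,da .
\end{gathered}
\end{equation}
The number $\alpha$ will be the rate of mass loss, and $h$ the rate of growth of $H$.

\begin{lemma}\label{lem:rates}
We have $h>15\alpha>0$.
\end{lemma}

\begin{proof}
Since $Q\bar F(e_0)=0$, we have $c_*\Sigma=4\int_\R\Psi_r\otimes\overline{\Psi_r}\,dr$ with $\Psi_r=Q\int_r^\infty F_a(e_0)\,da$. Put $r=\tan\theta$ and $z=-e^{2i\theta}$, so that $dr=4|1-z|^{-2}d\theta$. For $n\ge2$, \eqref{Fa} gives
\[
\jb{\Psi_r,e_n}=\frac{5(-1)^{n-1}q_n}{16\pi i}(1-z)\Big(\frac2{n^3-n}\sum_{j=0}^{n-2}z^j-\frac{n+2}{n(n+1)}z^{n-1}+\frac{z^n}{n+1}\Big).
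\]
By Parseval's identity,
\[
\Sigma_{nn}=\frac{q_n^2}{2(n^2-1)},\qquad \Sigma_{n,n+1}=\frac{q_nq_{n+1}}{4n(n+1)} .
\]
As $q_2^2=0.1536$, $q_3^2=0.08192$ and $q_{n+1}^2\le\frac{16}{25}q_n^2$, we get $0<\alpha\le\frac16q_2^2+\frac{25}{144}q_3^2<\frac1{25}$.

Let $E(f)=\jb{Af,f}$ and write $H=\|f\|_2^8E-\mathcal D$. By \eqref{Fa} and scaling, $\mathcal D$ and $d\mathcal D$ vanish on all Gaussians. By Lemma~\ref{lem:alg}, the quadratic part of $\mathcal D$ at $e_0$ is therefore $\jb{(L+1)Q\eta,Q\eta}$. So $\mathcal D$ contributes $-4\tr((L+1)\Sigma)$ to $h$. Since $V\ge0$, this is at least
\[
-4\tr((A+1)\Sigma)=-5\alpha-\sum_{n\ge2}q_n^2\Big(\frac{2n}{n^2-1}+\frac{2(2n+1)}{5n(n+1)}\Big).
\]

Next, $\cX_a\|f\|_2^2=0$ and $\cX_aE=\partial_aP_a$, and at $e_0$ we have $\int\cX_bP_a\,db=-\partial_aP_a$. Integrating by parts in $a$ and using \eqref{Fa}, we find
\[
\iint\kk\,\cX_b\cX_aE+2\int_{-\infty}^0\cX_aE=\iint\sgn(a-b)\,\cX_bP_a=\frac{4c_*}\pi\sum_{n\ge1}q_n^2I_n,
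\]
where
\begin{align*}
I_n&=\iint_{-\pi/2<\theta'<\theta<\pi/2}\cos^2\theta\cos^2\theta'\sin2n(\theta-\theta')\,d\theta\,d\theta'\\
&=\frac18\int_0^\pi\Big((\pi-s)(2+\cos2s)+\frac32\sin2s\Big)\sin2ns\,ds .
\end{align*}
Thus $I_1=\frac{15\pi}{64}$, and $I_n=\frac\pi{16}(\frac2n+\frac n{n^2-1})$ for $n\ge2$. So $E$ contributes $\frac65+\sum_{n\ge2}q_n^2(\frac2n+\frac n{n^2-1})$ to $h$.

Finally, the second derivative of the logarithm contributes
\[
-16c_*^{-1}\iint\kk\,\partial_aP_a\,\partial_bP_b=-32c_*^{-1}\int P_a(e_0)^2da=-\tfrac25 .
\]
Altogether,
\[
h\ge\frac45-5\alpha+\sum_{n\ge2}q_n^2\Big(\frac2n-\frac n{n^2-1}-\frac{2(2n+1)}{5n(n+1)}\Big).
\]
The bracket vanishes for $n=2$, and is at least $(2-\frac98-\frac45)/n>0$ for $n\ge3$. Hence $h\ge\frac45-5\alpha>15\alpha$.
\end{proof}

\section{Linear estimates}\label{sec:lin}

For a temperate weight $\mathfrak m(x,k)$, let $H(\mathfrak m)$ be the space with norm $\|\mathfrak m(x,k)\jb{f,e^{ik\cdot}e_0(\cdot-x)}\|_{L^2_{x,k}}$. We use the following standard facts; see \cite{G}. The spaces interpolate, $H(\mathfrak m)'=H(1/\mathfrak m)$, and $H(\jb x^s\jb k^r)=H^{r,s}$. An inclusion is compact if the ratio of the weights tends to zero. The operators $T_{\beta,\lambda}$ are bounded on $H(\mathfrak m)$ when the associated linear maps preserve $\mathfrak m$ up to constants. If a Weyl symbol and all its derivatives are $O(\mathfrak m^2)$, the operator maps $H(\mathfrak m)$ to its dual.

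Our local space is $Y=H(\jb k^{7/8}\jb{(x,k)}^{-5/4})$. The operators $T_{\beta,\lambda}$ are locally uniformly bounded on $Y$ and $Y'$, and
\begin{equation}\label{emb}
H^{s-3/8,-s}\subset Y\quad(0\le s\le\tfrac54),\qquad L^2+X\subset Y,\qquad Y'\subset L^2\cap X .
\end{equation}
With $w(a,x)=\jb a^{-7/2}e^{-x^2/(2\jb a^2)}$, we also put
\[
y(f)=\|w^{1/2}S(a)f\|_{L^2_{a,x}},\qquad \Theta(f)=\|w^{1/2}|S(a)f|^2\|_{L^2_{a,x}} .
\]

\begin{lemma}\label{lem:loc}
We have $y(f)\lesssim\min(\|f\|_Y,\|f\|_\cS)$ and $\Theta(f)\lesssim\|f\|_\cS\min(\|f\|_Y,\|f\|_\cS)$. The operator $V:Y\to Y'$ is compact, and $[x,V]$ and $[\partial_x,V]$ are bounded on $L^2$. For $T=T_{\beta,\lambda}$ with $(\beta,\lambda)$ near $(0,1)$, the operators $TVT^{-1}$ and $T(1-Q)T^{-1}$ are Lipschitz in $(\beta,\lambda)$ as maps $Y\to Y'$, and $|\jb{f,Te_n}|\lesssim_ny(f)$.
\end{lemma}

\begin{proof}
With $a=\tan\theta$, the Weyl symbol of $S(-a)wS(a)$ is $\cos^{7/2}\theta\,e^{-(x\cos\theta+k\sin\theta)^2/2}$. It is $O(\jb k^{5/2}\jb{(x,k)}^{-5/2})$, and its integral in $a$ is $O(\jb k^{3/2}\jb{(x,k)}^{-5/2})$. The same holds for all derivatives. This bounds $w^{1/2}S(a)f$ in $L^\infty_aL^2_x$ and in $L^2_{a,x}$. By interpolation,
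\[
y(f)+\|w^{1/2}S(a)f\|_{L^{8/3}_aL^2_x}\lesssim\|f\|_Y .
\]
The other bounds on $y$ and $\Theta$ follow from H\"older's inequality.

In the same way, the symbol of $V$ and its derivatives are $O(\jb k^2\jb{(x,k)}^{-3})$. This gives compactness and the commutator bounds. The derivatives of $|S(a)Te_0|^8$ in $(\beta,\lambda)$ are $O(w)$, which gives the Lipschitz bound for $V$. The one for $1-Q$ is clear. For the last claim, write $\jb{f,Te_n}=\int_0^1\jb{S(a)f,S(a)Te_n}\,da$.
\end{proof}

\begin{lemma}\label{lem:kato}
For $f=Qf$ we have $\|e^{-itL}f\|_{L^2_tY}\lesssim\min(\|f\|_2,\|f\|_X)$. Moreover,
\[
\Big\|\int_0^te^{-i(t-s)L}Qr(s)\,ds\Big\|_{L^\infty_t(L^2\cap X)\cap L^2_tY}\lesssim\|r\|_{L^2_tY'} .
\]
\end{lemma}

\begin{proof}
Let $R_0(z)=(A-z)^{-1}$ and $z=k^2/2$ with $\im k\ge0$. By the limiting absorption principle \cite{A}, $R_0(z):H^{-3/8,3/4}\to H^{3/8,-3/4}$ is continuous up to each side of $(0,\infty)$, and its norm is $O(|z|^{-1/8})$ at infinity. On even functions,
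\begin{equation}\label{R0}
R_0(z)g=R_D(z)g+\frac ike^{ik|x|}\int e^{ik|x'|}g(x')\,dx',
\end{equation}
where $R_D$ is the resolvent with a Dirichlet condition at $0$. The kernel of $R_D$ is $O(\min(|x|,|x'|))$, and its first derivatives are bounded. Its mixed derivative is a fixed delta kernel plus $O(|k|)$. By dominated convergence, $R_D(z):H^{-1,5/4}\to H^{1,-5/4}$ is continuous up to $z=0$. By \eqref{emb}, both statements hold for maps $Y'\to Y$.

We claim that, uniformly for $\re z\ge0$, $z\neq0$, including boundary values,
\begin{equation}\label{apr}
\psi=\psi^0+R_0(z)(V\psi+g)\quad\Longrightarrow\quad\|\psi\|_Y\lesssim\|\psi^0\|_Y+\|g\|_{Y'} .
\end{equation}
Otherwise there is a sequence with $\|\psi_n\|_Y=1$ and $\psi_n^0,g_n\to0$. The $z_n$ are then bounded. Along a subsequence $z_n\to z$, and $V\psi_n$ converges in $Y'$.

Suppose $z\neq0$. Then $\psi_n\to\psi=R_0(z)V\psi\ne0$. If $z>0$, the identity $\im\jb{V\psi,\psi}=0$ forces $\widehat{V\psi}(\pm k)=0$. As $\widehat{V\psi}$ is locally $C^{3/4}$, this implies $\psi\in L^2$. So $z$ is a nonreal or a positive eigenvalue of $L$, which is impossible.

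Suppose $z=0$. The coefficient of $e^{ik_n|x|}$ in \eqref{R0} stays bounded, because all other terms in the equation do. So a subsequence converges to $\psi=R_D(0)V\psi+\mathrm{const}\ne0$, and $L\psi=0$. For $x>0$ we have $\psi'=2\int_x^\infty V\psi$, so $\psi'\in L^2$ by Hardy's inequality. Testing against $e_0,e_1$ shows that $\psi=Q\psi$. Now apply Lemma~\ref{lem:spec} to $Q(\chi(\cdot/N)\psi)$, with $\chi$ a cutoff, and let $N\to\infty$. This gives $\psi'=0$, hence $\psi=0$, and \eqref{apr} is proved.

By \eqref{apr} and the Fredholm alternative, $(L-z)^{-1}Q:Y'\to Y$ is uniformly bounded for $\re z\ge0$. For $\re z<0$ the same follows from the bound $\|f\|_Y\lesssim\|f'\|_2\lesssim\|L^{1/2}f\|_2$ for $f=Qf$. Plancherel's theorem in $t$ now gives the retarded estimate in $L^2_tY$.

For $k>0$ let $\psi_k=(1-R_0(z-i0)V)^{-1}\cos kx$. The spectral density of $g\in Y'$ at $z$ is $(\pi k)^{-1}|\jb{g,\psi_k}|^2$. For $k\gtrsim1$ we have $\|\psi_k\|_Y\lesssim\|\cos kx\|_Y\lesssim k^{1/8}$. For small $k$ we have $\|\sin k|x|\|_Y\lesssim k^{3/4}$. By \eqref{R0} we may therefore write $\cos kx=\psi^0+R_0(z-i0)g$, with $g=O(k)e_0$ and $\|\psi^0\|_Y\lesssim k^{3/4}$. So $\|\psi_k\|_Y\lesssim k^{3/4}$ by \eqref{apr}. The density is thus $O(\min(z^{1/4},z^{-1/4})\|g\|_{Y'}^2)$. Plancherel's theorem gives
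\[
\|e^{-itL}f\|_{L^2_tY}\lesssim\|L^sf\|_2,\qquad |s|\le\tfrac18,\quad f=Qf .
\]
The remaining claims follow by duality and Lemma~\ref{lem:spec}.
\end{proof}

We now let the width vary. Fix a small absolute constant $c_1>0$. A positive, continuous, piecewise affine function $\rho$ on a compact interval is \emph{$K$-admissible} if the interval splits into at most $K$ blocks with the following two properties. On each block, $\sup\rho\le(1+c_1)\inf\rho$. The numbers $\upsilon=\sup|\rho\rho'|$ attached to the blocks satisfy $\sum\upsilon^{1/8}\le c_1$.

Put $T_b=T_{b,\rho(b)}$ and $Q_b=T_bQT_b^{-1}$. Let $U(b,b')$ be the unitary propagator generated by
\[
\mathcal A_b=T_b\big(i\rho^{-2}V+\rho'\rho^{-1}B\big)T_b^{-1},\qquad B=\big[[\partial_\lambda D_\lambda|_{\lambda=1},Q],Q\big].
\]
The finite rank operator $B$ is Kato's adiabatic correction. It ensures that $U(b,b')Q_{b'}=Q_bU(b,b')$. Let $\|f\|_{Y_b}=\rho(b)^{-1/4}\|T_b^{-1}f\|_Y$ and $\|f\|_{Y'_b}=\rho(b)^{-1/4}\|T_b^{-1}f\|_{Y'}$. Both scale like the norm of $X$. Norms $L^2$ in $b$ refer to the measure $\rho^{-2}db$.

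\begin{proposition}\label{prop:lin}
Let $\rho$ be $K$-admissible. If $f(b)=Q_bf(b)$ solves $\partial_bf=\mathcal A_bf+Q_b(\rho^{-2}r+g)$ for $b\ge b_0$, then
\[
\|f\|_{L^\infty X}+\|f\|_{L^2Y_b}\lesssim K\Big(\|f(b_0)\|_X+\|r\|_{L^2Y_b'}+\int\|g\|_X\,db\Big).
\]
\end{proposition}

\begin{proof}
Consider one block. By scaling and translation we may assume that it is $[0,\bar b]$ and that $\rho(0)=1$. Conjugate by $S(b)$, and call the resulting propagator and projections $\widetilde U$ and $\widetilde Q_b$. The generator becomes $-iL_b+[\partial_b\widetilde Q_b,\widetilde Q_b]$, where $L_b=\rho^{-2}D_\rho LD_\rho^{-1}$. By Lemma~\ref{lem:loc}, it differs from $-iL$ by $O(c_1)$ as a map $Y\to Y'$, and the same holds for $\widetilde Q_b-Q$. Apply $Q$ to the equation, use Lemma~\ref{lem:kato}, and absorb the perturbation. This proves the estimate on one block.

It remains to bound the homogeneous flow in $X$ uniformly across the blocks. By Lemma~\ref{lem:spec}, it suffices to prove that for $f=Qf$ and $\widetilde U=\widetilde U(\bar b,0)$,
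\begin{equation}\label{adi}
\|L_{\bar b}^{1/8}\widetilde Uf\|_2\le(1+C\upsilon^{1/8})\|L^{1/8}f\|_2 .
\end{equation}
Along the homogeneous flow, the derivative of $\jb{L_bf,f}$ is $\jb{(\partial_bL_b)f,f}=O(\upsilon\|f\|_Y^2)$. Hence, as forms on the range of $Q$,
\begin{equation}\label{en}
\widetilde U^*L_{\bar b}\widetilde U\le L+C\upsilon L^{1/4}.
\end{equation}
By Lemma~\ref{lem:kato}, the wave operator $\Omega f=\lim_{t\to\infty}e^{itL_{\bar b}}\widetilde Q_{\bar b}e^{-itL}f$ exists and satisfies $\|\Omega f-f\|_2\lesssim\|f\|_X$. It is an isometry that intertwines $L$ and $L_{\bar b}$. Duhamel's formula and the same lemma give $\|\widetilde Uf-e^{-i\bar bL}f\|_2\lesssim\|f\|_X$. Therefore
\begin{equation}\label{wave}
\|\widetilde Uf-\Omega e^{-i\bar bL}f\|_2\lesssim\|f\|_X .
\end{equation}
Split $z^{1/4}=c\int_0^\infty\frac z{z+s}s^{-3/4}ds$ at $s=\upsilon$ into $\varphi_0(z)+\varphi_1(z)$. Then $\varphi_0\lesssim\upsilon^{1/4}$, while $\varphi_1$ is operator monotone with $\varphi_1'\lesssim\upsilon^{-3/4}$. So \eqref{wave} and \eqref{en} give, respectively,
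\begin{align*}
\|\varphi_0(L_{\bar b})^{1/2}\widetilde Uf\|_2&\le\|\varphi_0(L)^{1/2}f\|_2+C\upsilon^{1/8}\|f\|_X,\\
\|\varphi_1(L_{\bar b})^{1/2}\widetilde Uf\|_2^2&\le\|\varphi_1(L)^{1/2}f\|_2^2+C\upsilon^{1/4}\|f\|_X^2 .
\end{align*}
Squaring the first inequality and adding the second proves \eqref{adi}.
\end{proof}

We will use a discrete form of this estimate. Let $b_0<b_1<\dots$ with $(b_{j+1}-b_j)\rho(b_j)^{-2}\approx\tau_j\le1$. If $f_0=Q_{b_0}f_0$ and $f_{j+1}=U(b_{j+1},b_j)f_j+Q_{b_{j+1}}(r_j+g_j)$, then
\begin{equation}\label{disc}
\max_j\|f_j\|_X+\Big(\sum_j\tau_j\|f_j\|_{Y_{b_j}}^2\Big)^{\frac12}\lesssim K\Big(\|f_0\|_X+\Big(\sum_j\tau_j^{-1}\|r_j\|_{Y'_{b_j}}^2\Big)^{\frac12}+\sum_j\|g_j\|_X\Big).
\end{equation}
Indeed, use the source $U(b,b_{j+1})Q_{b_{j+1}}(r_j+g_j)/(b_{j+1}-b_j)$ on $[b_j,b_{j+1}]$. On such an interval, $U$ and its inverse are bounded on $X$, $Y_{b_j}$ and $Y'_{b_j}$.

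\section{Blow-up analysis}\label{sec:blow}

We can now state the main result.

\begin{theorem}\label{main}
Let $p=4$ and $\omega>0$. There is $\delta_0>0$ such that the following holds for all $0<\delta\le\delta_0$ and all even $u_0\in H^1(\R)$ with $\|u_0-\delta e^{-x^2/2}\|_{H^1}\le\delta^4$. With probability at least $1-\omega$, the solution of \eqref{nls} blows up at a time $T^*\le\delta^{-33}$, and along a sequence $t_j\uparrow T^*$,
\[
u(t_j)=c_jD_{\lambda_j}(e_0+\tilde\eta_j),\qquad\|\tilde\eta_j\|_\cS\to0,\qquad\lambda_j\to0,\qquad\frac{\log|c_j|}{\log\lambda_j}\to\frac\alpha{h+5\alpha}.
\]
Here $\alpha$ and $h$ are the constants in \eqref{rates}.
\end{theorem}

\begin{corollary}\label{cor}
Let $g(t)=\mu t+\epsilon W_t$ with $\mu\in\R$ and $\epsilon>0$, and let $T,\omega>0$. For either sign, there are Gaussian data of arbitrarily small mass for which the solution of $i\partial_tu+\partial_x^2u\,\partial_tg=\pm|u|^8u$ blows up before time $T$ with probability at least $1-\omega$.
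\end{corollary}

\begin{remark}[Scope]
The mass $|c_j|^2$ of the collapsing core tends to zero. The proof uses $p=4$ through Lemma~\ref{lem:alg}. It does not decide what happens for $p\ne4$; in particular, it does not settle the conjectured global existence for $p<4$.
\end{remark}

In the proof, $\kappa=10^{-3}$ and $\eps$ is a small parameter. We write $a\lp b$ if $a\lesssim\eps^{-C\nu}b$ with an absolute constant $C$. The number $\nu>0$ is fixed so small that $C\nu\le\kappa/10$ for the finitely many $C$ that occur.

\subsection{One step}

Let $R\approx\eps^{18}$, and define $\ell$ and $\tau$ by
\begin{equation}\label{par}
c_*R^2\ell=\eps^{28},\qquad\tau=R\ell .
\end{equation}
Then $\ell\approx\eps^{-8}$, $\tau\approx\eps^{10}$ and $R\ell^{1/2}\approx\eps^{14}$. Consider $\partial_tf=iRF_{W_t}(f)$ with $f(0)=e_0+\eta$, where $\eta=Q\eta\in H^1$ and
\begin{equation}\label{hyp}
\|\eta\|_2\lesssim\eps^{-9/4},\qquad\|\eta\|_X\le\eps^{-\kappa},\qquad\|\eta\|_\cS\le\eps^{3-20\kappa},\qquad|W_0|\le\eps^5 .
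\end{equation}
Let $\Lambda_t(a)$ be the occupation density of $W$. Let $\ft$ be the first time at which $\Lambda_t(0)=\ell$, so that $W_\ft=0$. Put $\Lambda=\Lambda_\ft$ and $s_t=R\Lambda_t(0)\in[0,\tau]$. The effect of the interactions away from the core will be measured by
\[
\phi=\eps^{34}+R\int\big(\|S(a)\eta\|_\infty^8+1_{|a|>\ell}\,a^{-4}\big)\Lambda(a)\,da .
\]
We call the step \emph{good} if $\phi\le\eps^{5.6}$ and, for all $a\in\R$ and $t\le\ft$,
\begin{equation}\label{good}
\big|R1_{|a|\le\ell}\Lambda_t(a)-s_t\big|\le\eps^{14-\nu}\jb a^{1/2},\qquad R\Lambda(a)\le\eps^{-19}.
\end{equation}

\begin{lemma}\label{lem:lt}
We have
\[
\E\Lambda(a)=\ell+\kk(a,W_0),\qquad\operatorname{Cov}(\Lambda(a),\Lambda(b))=2\kk(a,b)(\ell+O(1)).
\]
In particular $\E\phi\lesssim\eps^{33.8}$. The first bound in \eqref{good} fails with probability $O(\eps^N)$ for every $N$, and the second with probability $O(\eps^{29})$.
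\end{lemma}

\begin{proof}
By Tanaka's formula, $\Lambda_t(a)-\Lambda_t(a')$ equals $\int_0^t(\sgn(W-a')-\sgn(W-a))\,dW$ plus a boundary term of size $O(|a-a'|)$. For $a'=0$ and $t=\ft$, the boundary term is $\kk(a,W_0)$. This gives the mean, for any starting point, and the covariance.

By the Ray--Knight theorems \cite{RY}, $\|\Lambda(a)\|_{L^q(\PP)}\lesssim_q\ell$ for $|a|\le\ell$, and $\Lambda(\pm a)$ are nonnegative martingales in $a\ge1$. The Burkholder--Davis--Gundy inequality then gives
\begin{equation}\label{bdg}
\big\|\sup\nolimits_{t\le\ft}|\Lambda_t(a)-\Lambda_t(a')|\big\|_{L^q(\PP)}\lesssim_q(\ell|a-a'|)^{1/2},\qquad|a|,|a'|\le\ell .
\end{equation}
Kolmogorov's criterion on unit intervals and a union bound give the first bound in \eqref{good} for $|a|\le\ell$. For $|a|>\ell$ it is trivial. The second follows from the maximal inequality $\PP(\sup\Lambda>K)\lesssim\ell/K$.
\end{proof}

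The leading normal component of the quadrature error is
\[
iRQ\int_{|a|\le\ell}F_a(e_0)\big(\Lambda(a)-\E\Lambda(a)\big)da .
\]
Replace this vector by zero when the first bound in \eqref{good} fails, subtract the mean, and call the result $\xi$. By \eqref{Fa}, $F_a(e_0)=O(\jb a^{-4})$ in every Schwartz seminorm. Hence Lemma~\ref{lem:lt} and \eqref{rates} give
\begin{equation}\label{xi}
\E\xi=0,\qquad\|\xi\|_{H^{2,2}}\lp\eps^{14}\ \text{ surely},\qquad\E\|\xi\|_2^2=\alpha\eps^{28}+O(\eps^{36}).
\end{equation}

\begin{proposition}\label{prop:step}
In a good step the solution exists up to time $\ft$, and $f(\ft)=cT_{\beta,\lambda}(e_0+\eta^+)$ with $\eta^+=Q\eta^+$. With $\mathsf r=\tau\big(\Theta(\eta)+\eps^4\|\eta\|_Y+\eps^{13}\big)$ we have
\begin{gather}
|c-e^{i\tau}|+|\beta-\tau|+|\lambda-1|\lp\eps^{14}+\eps^{-\kappa}\phi,\label{sa}\\
cT_{\beta,\lambda}\eta^+=\eta+i\tau V\eta+\xi+r+g,\qquad\|r\|_{Y'}\lp\mathsf r,\qquad\|g\|_X\lp\eps^{-\kappa}\phi,\label{sb}\\
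\big|\log|c|^2+2\re\jb{\eta,\xi}+\|\xi\|_2^2\big|\lp\mathsf r\|\eta\|_Y+\eps^{-9/4}\phi .\label{sc}
\end{gather}
\end{proposition}

\begin{proof}
Write $f(t)=G_{s_t}+\eta+\Delta_t$. Put $\mathsf G=S(W_t)G_{s_t}$, $z=S(W_t)(\eta+\Delta_t)$ and $\mathsf u=\mathsf G+z$. Call a time \emph{near} if $|W_t|\le\ell$, and \emph{far} otherwise. Note that $R\Lambda(a)\lp\tau$ for $|a|\le\ell$.

\emph{A priori bounds.} Suppose that $\int_0^t\|\partial_tf\|_X\le\eps^{-2\kappa}(\tau+\phi)$. Then the total variation of $\Delta$ in $X$ obeys the same bound up to a constant. Minkowski's inequality, \eqref{str} and \eqref{good} give
\begin{equation}\label{z8}
R\int_0^t\|z\|_\infty^8\lesssim\phi+\eps^{-19-16\kappa}(\tau+\phi)^8\lesssim\phi .
\end{equation}
So $R\int_0^t\|\mathsf u\|_\infty^8\lp\tau+\phi$, and
\begin{equation}\label{var}
\int_0^t\|\partial_tf\|_X\lp\eps^{-\kappa}(\tau+\phi),\qquad\int_0^t\|\partial_tf\|_2\lp\tau+\eps^{-9/4}\phi .
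\end{equation}
This improves the assumption. By continuity and Gronwall's lemma in $H^1$, the solution exists and satisfies these bounds up to time $\ft$.

\emph{The outer part.} At far times let $\chi=1$. At near times let $\chi$ be a smooth real cutoff in $|\mathsf u|/|\mathsf G|$, equal to $0$ below $2$ and to $1$ above $3$. Put
\[
g_t=iR\Gamma\int_0^tS(-W)\big(\chi|\mathsf u|^8\mathsf u\big).
\]
At near times, $\chi|\mathsf u|^8\mathsf u$ is a $C^1$ function of $(\mathsf G,z)$ with gradient $O(|z|^8)$. So \eqref{z8} and the characterization of $X$ by differences give $\int\|\partial_tg\|_X\lesssim\eps^{-\kappa}\phi$ and $\int\|\partial_tg\|_2\lesssim\eps^{-9/4}\phi$. Since $\chi$ is real, $\re\jb{f,\partial_tg}=0$. Moreover $\|f-\eta\|_2\lesssim1$ by \eqref{var}. Hence
\begin{equation}\label{g}
\|g\|_X\lp\eps^{-\kappa}\phi,\qquad\|g\|_2+|\re\jb{\eta,g}|\lp\eps^{-9/4}\phi .
\end{equation}
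Any term of size $\lp\eps^{-\kappa}\phi$ in $Y'$ also satisfies \eqref{g}, and we absorb such terms into $g$.

\emph{The inner part.} At near times, $(1-\chi)|\mathsf u|^8\mathsf u$ equals the first order Taylor polynomial of $|\mathsf u|^8\mathsf u$ at $\mathsf G$, up to an error $O(|\mathsf G|^7|z|^2)=O(w|z|^2)$. We treat the three terms in turn. By Cauchy--Schwarz and the occupation formula,
\[
\Big\|R\int_{\rm near}S(-W_t)\psi_t\,dt\Big\|_{Y'}^2\lp\tau R\int_{\rm near}\|w(W_t,\cdot)^{-1/2}\psi_t\|_2^2\,dt .
\]

The term of order zero, minus the increment of $G_{s_t}$, is
\[
i\int da\int_0^tF_a(G_{s_{t'}})\,d_{t'}\big(R1_{|a|\le\ell}\Lambda_{t'}(a)-s_{t'}\big).
\]
Integrate by parts in $t'$ and use \eqref{good}. Up to an error $\lp\tau\eps^{14}$ in $Y'$, we obtain
\[
\tilde\xi_t=i\int F_a(e_0)\big(R1_{|a|\le\ell}\Lambda_t(a)-s_t\big)da .
\]
In $Y'$ we have $\|\tilde\xi_t\|\lp\eps^{14}$ and $Q\tilde\xi_\ft=\xi+O(R|W_0|+\tau\ell^{-3})=\xi+O(\tau\eps^{13})$.

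In the linear term, the coefficients and their $s$-derivatives are $O(\jb a^{-1/2}w)$. By \eqref{good} and Lemma~\ref{lem:alg}, the contribution of $\eta$ is $is_tV\eta$, up to an error $\lp\eps^{14}y(\eta)$ in $Y'$. The quadratic term in $\eta$ is $\lp\tau\Theta(\eta)$. Since $X\subset L^4$, the linear and quadratic terms in $\Delta$ are $\lp\tau\sup_t\|\Delta_t\|_X$.

These bounds imply $\sup_t\|\Delta_t\|_X\lp\eps^{14}+\tau y(\eta)+\eps^{-\kappa}\phi$. Inserting this once more, we get
\[
\Delta_\ft=i\tau V\eta+\tilde\xi_\ft+r+g,\qquad\|r\|_{Y'}\lp\mathsf r_0:=\tau\big(\Theta(\eta)+\eps^4y(\eta)+\eps^{13}\big).
\]
By Lemma~\ref{lem:loc}, $\mathsf r_0\lesssim\min(\mathsf r,\eps^{14})$.

\emph{Modulation.} We solve $\jb{f(\ft)-cT_{\beta,\lambda}e_0,T_{\beta,\lambda}e_n}=0$ for $n=0,1$. At $(e^{i\tau},\tau,1)$ the left side is
\[
\jb{S(\tau)(\eta+\Delta_\ft),e_n}=\jb{\eta-i\tau L\eta+\tilde\xi_\ft,e_n}+\text{error}=\jb{\tilde\xi_\ft,e_n}+\text{error},
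\]
with an error $\lp\mathsf r_0+\eps^{-\kappa}\phi$. The differential differs from a fixed invertible map by $O(\tau+y(\eta)+\|\Delta_\ft\|_X)$. The inverse function theorem gives \eqref{sa}. It also shows that $cT_{\beta,\lambda}e_0-G_\tau=(1-Q)\tilde\xi_\ft$, up to an error $\lp\mathsf r_0+\eps^{-\kappa}\phi$ in $Y'$. This proves \eqref{sb}, with $g$ as in \eqref{g}.

Finally, conservation of mass gives $|c|^2-1=\|\eta\|_2^2-\|cT_{\beta,\lambda}\eta^+\|_2^2$. Insert \eqref{sb}, and use $\re\jb{\eta,iV\eta}=0$, \eqref{xi} and \eqref{g}. This yields \eqref{sc}.
\end{proof}

\begin{proposition}\label{prop:H}
We have $H(f(0))=\frac14+O(\eps^5)$. There is a centered random variable $\zeta$, determined by the path up to $\ft$, with $\|\zeta\|_{L^q(\PP)}\lesssim_q\eps^{14}$ for all $q<\infty$, such that in a good step
\[
\big|\log H(f(\ft))-\log H(f(0))-h\eps^{28}-\zeta\big|\lp\eps^{29}+\eps^{-9/4}\phi+R|W_0+\tau| .
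\]
\end{proposition}

\begin{proof}
Since $\eta\perp\bar F(e_0)$, we have $|H(f(0))-\frac14|\lesssim\|\eta\|_\cS^2+\|\eta\|_\cS^8\|\eta\|_2^2\lesssim\eps^5$.

We have $\cX_aH=2\re\jb{\bar F,iF_a}$. So $\cX_a\log H$ and $\cX_b\cX_a\log H$ are built from $1/H$ and from $L^2$ pairings of $\bar F$, $D\bar F$, $F_a$, $DF_a$ and $F_b$. Every term of the second expression is linear in $F_b$ and in $(F_a,DF_a)$. Both expressions have integral zero in $a$.

Let $n_a=\|S(a)f_1\|_\infty+\|S(a)f_2\|_\infty$. Pointwise estimates give
\begin{equation}\label{lip}
\begin{gathered}
\|F_a(f_1)-F_a(f_2)\|_2\lesssim n_a^8\|f_1-f_2\|_2,\\
\|DF_a(f_1)-DF_a(f_2)\|_{L^2\to L^2}\lesssim n_a^7\|S(a)(f_1-f_2)\|_\infty,\\
\|F_a(e_0+\psi)-F_a(e_0)\|_2\lesssim\jb a^{-7/2}\|S(a)\psi\|_\infty+\|S(a)\psi\|_\infty^8\|\psi\|_2 .
\end{gathered}
\end{equation}
In particular, $1/H$ and $\int(\|F_a\|_2+\|DF_a\|_{L^2\to L^2})\,da$ are $O(1)$ along the step.

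The increment of $\log H$ is exactly
\[
R\int_0^\ft\cX_{W_t}\log H(f(t))\,dt .
\]
Far times contribute $\lp\eps^{-9/4}\phi$. At near times we expand once more:
\[
\cX_a\log H(f(t))=\cX_a\log H(f(0))+R\int_0^t\cX_{W_{t'}}\cX_a\log H(f(t'))\,dt' .
\]
Far times $t'$ contribute $\lp\tau\eps^{-9/4}\phi$ to the total. By \eqref{z8}, \eqref{var} and \eqref{lip}, replacing $f(t')$ by $f(0)$ costs $\lp\eps^{-\kappa}\tau(\tau+\eps^{-9/4}\phi)^2$. Up to admissible errors, the increment is therefore
\[
I=R\int_0^\ft\varphi(W_t)\,dt+R^2\iint_{t'<t<\ft}\psi(W_{t'},W_t)\,dt'dt .
\]
Here $\varphi(a)$ and $\psi(b,a)$ are $\cX_a\log H$ and $\cX_b\cX_a\log H$ at $f(0)$, cut off to $|a|,|b|\le\ell$.

By \eqref{hyp} and \eqref{lip}, the functions $\varphi$ and $\psi$ are within $O(\eps^2)$ of the uncut expressions at $e_0$, in $L^1(\jb a\,da)$ and $L^1(\jb b\,da\,db)$ respectively. The cancellation in $a$ gives
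\[
\Big|\int\varphi\,da\Big|+\int\Big|\int\psi\,da\Big|\,db\lesssim\eps^{21}.
\]
Given the past at time $t'$, the expected remaining local time at $a$ is $\ell-\Lambda_{t'}(0)+\kk(a,W_{t'})$. Hence
\[
\E I=R\int\varphi(a)\kk(a,W_0)\,da+R^2\iint\psi(b,a)\kk(a,b)\big(\ell+\kk(b,W_0)\big)\,da\,db+O(\eps^{31}).
\]
Now $\kk(a,W_0)=2\min(|a|,\tau)1_{a<0}+O(|W_0+\tau|)$, and $R\tau=R^2\ell=\eps^{28}/c_*$. By \eqref{rates}, $\E I=h\eps^{28}+O(\eps^{30}+R|W_0+\tau|)$. Take $\zeta=I-\E I$. Its moments are bounded by \eqref{bdg}.
\end{proof}

\subsection{Iteration}

By the implicit function theorem, $u_0=c_0T_{\beta_0,\lambda_0}(e_0+\eta_0)$ with $\eta_0=Q\eta_0$, $|c_0|\approx\delta$ and $|\beta_0|+|\lambda_0-1|+\|\eta_0\|_{H^1}\lesssim\delta^3$. Define the deterministic sequences
\[
\sigma_0=0,\qquad\eps_j=|c_0|^{4/9}e^{-2\alpha\sigma_j/9},\qquad\sigma_{j+1}=\sigma_j+\eps_j^{28}.
\]
Then $\sigma_j\to\infty$. Let $\cW_j=\{i\le j:\sigma_j-\sigma_i\le1\}$.

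We construct stopping times $t_j$, starting from $t_0=0$, and decompositions
\[
v(t_j)=c_j\mathsf T_j(e_0+\eta_j),\qquad\mathsf T_j=T_{\beta_j,\lambda_j},\qquad\eta_j=Q\eta_j .
\]
Step $j$ is the step of the previous subsection for the rescaled equation \eqref{resc}, with $\eps=\eps_j$ and $R=|c_j|^8$. Its Brownian motion starts at $x_j=\lambda_j^{-2}(W_{t_j}-\beta_j)$, and all its quantities carry the index $j$. The sequence $\beta_j$ need not increase, so we also use the regularized sequence
\[
b_0=\beta_0,\qquad b_{j+1}=b_j+\tau_j(\lambda_j^2+\beta_j-b_j).
\]
Note that $b_{j+1}$ is known at time $t_j$. The induction hypotheses are
\begin{gather}
\Big|\log\frac{|c_j|^2}{|c_0|^2}+\alpha\sigma_j\Big|\le1,\qquad\Big|\log\frac{|c_j|^{10}}{|c_0|^{10}\lambda_j^2}-h\sigma_j\Big|\le2\nu\log\frac1{\eps_j},\label{B1}\\
|x_j|\le\eps_j^5,\qquad|\beta_j-b_j|\le\eps_j^3\lambda_j^2,\label{B2}\\
\|\eta_j\|_X^2+\sum_{i\in\cW_j}\tau_i\|\eta_i\|_Y^2\le\eps_j^{-2\kappa},\qquad\|\eta_j\|_\cS\le\eps_j^{3-20\kappa},\qquad\sum_{i\in\cW_j}\tau_i\Theta(\eta_i)^2\le\eps_j^6 .\label{B3}
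\end{gather}
They hold for $j=0$. Together with conservation of mass, they imply $|c_j|^8\approx\eps_j^{18}$ and \eqref{hyp}.

Let $J_*\le\infty$ be the first $j$ such that step $j-1$ is not good or one of \eqref{B1}--\eqref{B3} fails. The event $\{j<J_*\}$ is determined at time $t_j$. We stop all martingales at $J_*$. Our aim is to show that $J_*=\infty$ with probability $1-o(1)$ as $\delta\to0$.

\begin{lemma}\label{lem:par}
With probability $1-o(1)$ the following holds for all finite $j\le J_*$. All steps before $j$ are good, \eqref{B1} and \eqref{B2} hold at $j$, and
\begin{equation}\label{mod}
|\log(\lambda_j/\lambda_i)|\lesssim\eps_j^{-\nu}(\sigma_j-\sigma_i)^{1/2}+\eps_j^{3-2\kappa},\qquad i\in\cW_j .
\end{equation}
\end{lemma}

\begin{proof}
Cut the $\sigma$-axis into unit intervals. On one of them, all $\eps_j$ are comparable to some $\eps$, there are $O(\eps^{-28})$ steps, and $\sum\tau_j\lesssim\eps^{-18}$. Since $\eps$ decreases geometrically from one interval to the next, we may discard on each of them an event of probability $O(\eps^c)$, $c>0$.

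By Lemma~\ref{lem:lt} and Markov's inequality, we may assume that all steps are good and that $\sum\phi_j\le\eps^{5.7}$ on each interval. By \eqref{B3} and Cauchy--Schwarz, the errors in \eqref{sc} then sum to $\lp\eps^{3-\kappa}$. The martingale with differences $2\re\jb{\eta_j,\xi_j}+\|\xi_j\|_2^2-\E[\|\xi_j\|_2^2\,|\,\mathcal F_{t_j}]$ has quadratic variation $\lp\eps^{18-2\kappa}$ on the interval. By Doob's inequality we may assume that it varies by at most $\eps^8$. Hence, for $i\in\cW_j$,
\[
\log(|c_j|^2/|c_i|^2)=-\alpha(\sigma_j-\sigma_i)+O(\eps^{3-2\kappa}).
\]

Since $W_{t_{j+1}}=\beta_j$, \eqref{sa} gives $|x_{j+1}+\tau_{j+1}|\lp\eps^{14}+\eps^{-\kappa}\phi_j$. This proves the first part of \eqref{B2}. Put $M_j=\sum_{i<j}\zeta_i$. We sum Proposition~\ref{prop:H}, and use \eqref{sa} for the last step if $j=J_*$. This gives
\begin{equation}\label{Hlaw}
\log\frac{|c_j|^{10}\lambda_j^{-2}}{|c_i|^{10}\lambda_i^{-2}}=\big(h+O(\eps^{1/2})\big)(\sigma_j-\sigma_i)+M_j-M_i+O(\eps^3+|\zeta_{j-1}|).
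\end{equation}
By the Burkholder--Davis--Gundy inequality, $\|M_j-M_i\|_{L^q(\PP)}\lesssim_q(\sigma_j-\sigma_i)^{1/2}$. By a union bound with $q$ large, we may assume that $|M_j-M_i|\le\eps^{-\nu}(\sigma_j-\sigma_i)^{1/2}$ for $i\in\cW_j$. This proves \eqref{mod}.

Doob's inequality on dyadic ranges of $\sigma$ shows that $|M_j|\le\nu\log(1/\eps_j)$ for all $j$, except with probability $O(1/\log(1/\eps_0))$. The other errors are summable over the unit intervals, so \eqref{B1} follows.

Finally, $\mathsf d_j=(\beta_j-b_j)/\lambda_j^2$ satisfies $|\mathsf d_{j+1}-(1-\tau_j)\mathsf d_j|\lp\tau_j\eps^4+\eps^{-\kappa}\phi_j$ by \eqref{sa}. Iterating over $\cW_j$ gives $|\mathsf d_j|\lp\eps^4$, which completes \eqref{B2}.
\end{proof}

The size of the core in $X$ is $\fu_j=|c_j|\lambda_j^{-1/4}$. By \eqref{B1}, it equals $\bar\fu_j=|c_0|e^{(h+\alpha)\sigma_j/8}$ up to a factor $\eps_j^{\pm\nu}$. The inequality $h>15\alpha$ says exactly that
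\begin{equation}\label{mono}
\bar\fu_j\,\eps_j^9\quad\text{is increasing in }j .
\end{equation}
This is why old radiation never dominates recent radiation.

Fix an index $J$, put $\eps=\eps_J$, and let $\vartheta\in\{\kappa/2,\,3-10\kappa\}$. Let the \emph{grid} be $\eps^{C_1}\mathbb Z\cap[-\eps^{-C_1},\eps^{-C_1}]$, with $C_1$ a large constant. Let $\mathcal R_{J,\vartheta}$ be the set of $\eps^{-4\nu}$-admissible paths with at most $\eps^{-2\vartheta-4\nu}$ nodes, all of whose coordinates lie on the grid. This set is deterministic, and $\log\#\mathcal R_{J,\vartheta}\lp\eps^{-2\vartheta}$. For $\rho\in\mathcal R_{J,\vartheta}$ define
\[
Z^\rho(b)=\sum_{i<J}\chi_i\,1_{b_{i+1}\le b}\,U(b,b_{i+1})Q_{b_{i+1}}\,c_i\mathsf T_i\xi_i .
\]
Here $\chi_i=1$ if $i<J_*$ and $\rho$ is defined on $[b_i,b_{i+1}]$ with values in $[\lambda_i/2,2\lambda_i]$. Otherwise $\chi_i=0$. For fixed $\rho$, the summands are martingale differences.

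\begin{lemma}\label{lem:Z}
With probability $1-o(1)$, for all $J$, both $\vartheta$, all $\rho\in\mathcal R_{J,\vartheta}$ and all grid points $b$ in the domain of $\rho$,
\begin{gather}
\|Z^\rho(b)\|_X+\|Z^\rho\|_{L^2Y_b}\lp\bar\fu_J\eps^{-\vartheta},\label{Z1}\\
\|Z^\rho(b)\|_\cS\lp\big(\bar\fu_J\eps^{9-\vartheta}\|Z^\rho(b)\|_X\big)^{1/2}+\bar\fu_J\eps^9 .\label{Z2}
\end{gather}
\end{lemma}

\begin{proof}
We use the following tail bound \cite{P}. If martingale differences in a Hilbert space are bounded by constants $a_i$ with $\sum a_i^2\le a^2$, their sum exceeds $sa$ in norm with probability at most $2e^{-s^2/2}$. For real differences, the usual exponential supermartingale gives the same bound with predictable $a_i$. We take $s=\eps^{-\vartheta-C\nu}$. The resulting probabilities can be summed over $\rho$, over polynomially many further parameters, and over $J$.

By Proposition~\ref{prop:lin} and \eqref{xi}, the $i$-th summand has norm $\lp\bar\fu_i\eps_i^{14}$ in both Hilbert spaces in \eqref{Z1}. Since $\sum_{i<J}\eps_i^{28}=\sigma_J\lp1$, we get \eqref{Z1}.

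Next let $\varphi$ be a fixed linear functional of norm $O(1)$ on $X$. Let $n_i$ be the norm of $r\mapsto\chi_i1_{b_{i+1}\le b}\,\varphi(U(b,b_{i+1})Q_{b_{i+1}}r)$ on $Y'_{b_i}$. It is known at time $t_i$. Spreading the sources over the disjoint intervals $[b_i,b_{i+1}]$ as in \eqref{disc}, we get $\sum\tau_in_i^2\lp1$ by duality. The $i$-th summand of $\varphi(Z^\rho(b))$ is
\[
\lp\bar\fu_i\eps_i^{14}n_i\lesssim\bar\fu_J\eps^9\tau_i^{1/2}n_i,
\]
by \eqref{mono}. So we may assume that
\begin{equation}\label{Z3}
|\varphi(Z^\rho(b))|\lp\bar\fu_J\eps^{9-\vartheta}
\end{equation}
for any deterministic family of polynomially many $\varphi$.

Write $Z=Z^\rho(b)$. We have the crude bound $\|Z\|_{H^1}+\|xZ\|_2\le\eps^{-C}$. For the $H^1$ norm it follows from unitarity and the energy identity used for \eqref{en}. For the weight, commute $x$ with the generator and use Lemma~\ref{lem:loc}.

Let $\Pi_N$ be the Littlewood--Paley projections. By the crude bound, the frequencies outside a range $\eps^{C'}\le N\le\eps^{-C'}$ contribute at most $\bar\fu_J\eps^9$ to $\|Z\|_X$. For the other $N$, consider $N^{-1/4}S(a)\Pi_NZ(x)$. For fixed $(a,x)$ this is a functional of norm $O(1)$ on $X$. By the crude bound and the dispersive estimate, it is at most $\bar\fu_J\eps^9$ outside a box of polynomial size in $(a,x)$, and it has a polynomial Lipschitz constant. So \eqref{Z3} on a net bounds it for all $(a,x)$. By the first estimate in \eqref{str},
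\[
\|\Pi_NZ\|_\cS^2\lesssim\|Z\|_X\cdot N^{-1/4}\|S(a)\Pi_NZ\|_{L^\infty_{a,x}} .
\]
Summing over the $O(\log(1/\eps))$ values of $N$ gives \eqref{Z2}.
\end{proof}

\begin{lemma}\label{lem:close}
On the events of Lemmas~\ref{lem:par} and~\ref{lem:Z}, we have $J_*=\infty$.
\end{lemma}

\begin{proof}
Suppose that $J=J_*<\infty$, and let $\eps=\eps_J$. By Lemma~\ref{lem:par}, it suffices to prove \eqref{B3} at $J$.

\emph{Choice of the path.} Interpolate the points $(b_j,\lambda_j)$ at indices whose spacing in $\sigma$ is $\approx\eps_j^{2\vartheta+2\nu}$. Continue by a constant up to $b_{J+1}$, and round the nodes to the grid. By \eqref{mod}, the resulting path satisfies
\[
|\rho/\lambda_j-1|\lesssim\eps_j^\vartheta,\qquad|\rho\rho'|\lesssim\eps_j^{18-\vartheta-2\nu}\le\eps_j^{14}\qquad\text{on }[b_j,b_{j+1}],\quad j\le J .
\]
Blocks of length $\approx\eps_j^{3\nu}$ in $\sigma$ show, again by \eqref{mod}, that $\rho\in\mathcal R_{J,\vartheta}$. For this path $\chi_i=1$ for all $i<J$.

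\emph{Decomposition of the radiation.} Put $w_j=c_j\mathsf T_j\eta_j$. In the frame $\mathsf T_j$, the interval $[b_j,b_{j+1}]$ has length $\tau_j(1+O(\eps_j^3))$. The generator there is $iV+O(\eps_j^\vartheta)$ as a map $Y\to Y'$, by \eqref{B2} and Lemma~\ref{lem:loc}. So \eqref{sb} becomes
\[
w_{j+1}=U(b_{j+1},b_j)w_j+c_j\mathsf T_j(\xi_j+r_j'+g_j),\qquad\|r_j'\|_{Y'}\lp\mathsf r_j+\tau_j\eps_j^\vartheta\|\eta_j\|_Y .
\]
For $j<J$, \eqref{B3} and the bound on $\sum\phi_i$ give
\[
\Big(\sum_{i\in\cW_j}\tau_i^{-1}\|r_i'\|_{Y'}^2\Big)^{1/2}+\sum_{i\in\cW_j}\|g_i\|_X\lp\eps_j^{\vartheta-\kappa}.
\]
Apply \eqref{disc} to $Q_{b_j}w_j-Z^\rho(b_j)$. There are $O(\log(1/\eps))$ unit intervals, so by \eqref{mono} the right side is $\lp\bar\fu_J\eps^{\vartheta-\kappa}$. In addition, $(c_j\mathsf T_j)^{-1}(1-Q_{b_j})w_j$ is $O(\eps_j^\vartheta\|\eta_j\|_Y)$ in $Y'$.

Write $\eta_j=\eta_j'+\eta_j''$ with $\eta_j'=(c_j\mathsf T_j)^{-1}Z^\rho(b_j)$. For a sequence $f$ put
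\[
\mathcal N(f)^2=\max_{j\in\cW_J}\|f_j\|_X^2+\sum_{j\in\cW_J}\tau_j\|f_j\|_Y^2 .
\]
We have shown that
\begin{equation}\label{rem}
\mathcal N(\eta'')\lp\eps^{\vartheta-\kappa}+\eps^\vartheta\mathcal N(\eta).
\end{equation}
Each interval $[b_j,b_{j+1})$ contains a grid point $b$, and there $Z^\rho(b)=U(b,b_j)Z^\rho(b_j)$. This propagator is $1+O(\tau_j)$ on $X$ and on $Y_{b_j}$. So the bounds of Lemma~\ref{lem:Z} transfer to $\eta'$.

\emph{Closing the estimates.} First take $\vartheta=\kappa/2$. Then \eqref{Z1} and \eqref{rem} give $\mathcal N(\eta)\lp\eps^{-\kappa/2}$. This proves the first part of \eqref{B3}.

Now take $\vartheta=3-10\kappa$. Then \eqref{rem} gives $\mathcal N(\eta'')\lp\eps^{3-11\kappa}$, and hence $\mathcal N(\eta')\lp\eps^{-\kappa/2}$. By \eqref{Z2}, $\|\eta_j'\|_\cS\lp\eps^{3+4\kappa}$ for $j\in\cW_J$. So $\|\eta_J\|_\cS\lp\eps^{3-11\kappa}$, which proves the second part. Finally, $\Theta(\eta_j)\lesssim\Theta(\eta_j')+\Theta(\eta_j'')$, and Lemma~\ref{lem:loc} gives
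\[
\Big(\sum_{j\in\cW_J}\tau_j\Theta(\eta_j)^2\Big)^{1/2}\lp\eps^{3+4\kappa}\mathcal N(\eta')+\mathcal N(\eta'')^2\lp\eps^{3+3\kappa}.
\]
This proves the third part and contradicts the definition of $J_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{lem:close}, $J_*=\infty$ with probability $1-o(1)$, uniformly in $u_0$.

Conditionally on the past, $t_{j+1}-t_j$ has the law of the time a Brownian motion needs to reach the level $\lambda_j^2(\ell_j+|x_j|)$. So the conditional expectation of $\min(T,t_{j+1}-t_j)$ is $O(T^{1/2}\lambda_j^2\ell_j)$. By \eqref{par}, \eqref{B1} and $h>15\alpha$,
\[
\sum_{j<J_*}\lambda_j^2\ell_j\lesssim|c_0|^{-16}\sum_j(\sigma_{j+1}-\sigma_j)\,e^{-(h-3\alpha)\sigma_j}\eps_j^{-2\nu}\lesssim\delta^{-16.1}.
\]
By Markov's inequality, $\sum_{j<J_*}(t_{j+1}-t_j)$ exceeds $T=\delta^{-33}$ with probability $O(\delta^{0.4})$.

On $\{J_*=\infty\}$, Proposition~\ref{prop:H} and \eqref{B1} show that $H(v(t_j))\to\infty$. Since $H(f)\lesssim\|f\|_{H^1}^{10}$, it follows that $T^*=\lim t_j$.

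Finally, $u(t_j)=c_jD_{\lambda_j}S(x_j)(e_0+\eta_j)$, with $x_j\to0$ and $\|\eta_j\|_\cS\to0$. By the strong law for martingales, $M_j/\sigma_j\to0$ almost surely. So \eqref{B1} and \eqref{Hlaw} give $\log|c_j|\sim-\alpha\sigma_j/2$ and $\log\lambda_j\sim-(h+5\alpha)\sigma_j/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
After rescaling $x$, we may assume $\epsilon=\frac12$. Fix a small Gaussian $u_0$ as in Theorem~\ref{main}, with $\omega/2$ in place of $\omega$. The datum $D_\lambda u_0$ has the same mass. For $\mu=0$, \eqref{resc} shows that it blows up by time $\lambda^4\delta^{-33}$ with probability at least $1-\omega/2$. This event depends only on the path up to that time. By the Cameron--Martin theorem, the laws of Brownian motion with and without a constant drift on $[0,\lambda^4\delta^{-33}]$ have total variation distance $o(1)$ as $\lambda\to0$. It remains to take $\lambda$ small.
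\end{proof}

\end{document}
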